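\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\amb}{\mathcal N}
\newcommand{\camb}{\overline{\nabla}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\ricd}{{\rm Ric}_\phi^\infty}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Area}{{\rm Area}}
\newcommand{\supp}{{\rm supp}\,}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\begin{center}
\rule{15cm}{1.5pt}\vspace{.5cm}

{\Large\bf Embedded Stable Hypersurfaces, Manifolds with Density\\[3mm] and do Carmo's problem in every dimension}\vspace{.3cm}

\rule{15cm}{1.5pt}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
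\end{center}

\begin{abstract}
We prove that a connected, properly embedded hypersurface of $\R^{n+1}$ with constant mean curvature and finite index is either minimal or a round sphere. This answers a question of do Carmo for properly embedded hypersurfaces in every dimension, with no assumption on area growth or curvature.

Behind this result is an a priori area estimate for stable boundaries of nonzero constant weighted mean curvature in a manifold with density. It yields a sharp bound for the area in terms of the index, and a radius estimate in all dimensions. It also shows that, in bounded geometry, such a boundary of finite index inherits $\phi$-parabolicity and upper bounds on volume growth from the ambient space.

We finish with applications to manifolds of nonnegative Ricci curvature, to hyperbolic space, and to translating solitons of the forced Mean Curvature Flow.
\end{abstract}

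{\bf Keywords:} Manifolds with density, Constant mean curvature, Stability, Morse index, Gradient Schr\"odinger operators, Inscribed radius.

\section{Introduction}

A {\bf manifold with density} $(\amb^{n+1},g,\phi)$ is a Riemannian manifold in which volumes and areas are measured with a smooth weight $e^\phi$. We denote these measures by $V_\phi$ and $A_\phi$. The corresponding curvature is the {\bf Bakry-\'Emery-Ricci tensor} $\ricd=\Ric-\camb^2\phi$.

Let $\Sigma$ be a hypersurface with unit normal $N$, second fundamental form $A(X,Y)=\ip{\camb_XY}{N}$ and mean curvature $H={\rm tr}\,A$. Thus a Euclidean sphere has $H>0$ for the inner normal. The {\bf weighted mean curvature} is
$$H_\phi=H-\ip{\camb\phi}{N},$$
and $H_\phi\equiv\lambda$ is the Euler-Lagrange equation of $A_\phi-\lambda V_\phi$. The second variation is governed by the gradient Schr\"odinger operator
$$L_\phi=\Delta_\phi+q,\qquad \Delta_\phi=\Delta+\ip{\nabla\phi}{\nabla\,\cdot\,},\qquad q=|A|^2+\ricd(N,N).$$
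An open subset of $\Sigma$ is {\bf stable} if
\begin{equation}\label{Eq:Stable}
\int_\Sigma\left(|\nabla u|^2-qu^2\right)dA_\phi\ge0
\end{equation}
for all Lipschitz functions $u$ with compact support in it. The {\bf index} is the supremum of the dimensions of the spaces of such functions on which this form is negative definite.

J. M. Espinar \cite{Es} proved two kinds of results on complete stable hypersurfaces. In any dimension, if $\ricd\ge0$ and $\Sigma$ is $\phi$-parabolic, then $\Sigma$ is totally geodesic. For surfaces he needed no parabolicity, and he extended H. Rosenberg's diameter estimate \cite{Ro} to the weighted setting. One would like to know what remains in higher dimensions when nothing is assumed about the size of $\Sigma$.

This is a well-known problem already in Euclidean space with constant density. M. do Carmo \cite{dC} asked: {\it is a complete noncompact stable hypersurface of constant mean curvature in $\R^{n+1}$ necessarily minimal?} The question is usually posed for finite index as well.

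The answer is affirmative in low dimensions. For $n=2$ this is due to A. da Silveira \cite{Si} and to F. J. L\'opez and A. Ros \cite{LR}. For $n=3,4$ it is due to X. Cheng \cite{Ch} and to M. F. Elbert, B. Nelli and H. Rosenberg \cite{ENR}. Recently, J. Chen, H. Hong and H. Li \cite{CHL} treated $n=5$, and Z. Wang \cite{Wa} treated $n\le6$. This is exactly the range in which the stable Bernstein theorem holds (see \cite{HLW} and references therein). For $n\ge7$ there are nonflat area-minimizing hypersurfaces \cite{BDG}, so stability gives no pointwise curvature estimate.

In arbitrary dimension, the answer was known to be affirmative if the area growth is assumed to be polynomial (H. Alencar and M. do Carmo \cite{AdC}) or subexponential (cf. \cite{dCZ,INS}). We will show that, for properly embedded hypersurfaces, polynomial growth is a consequence of stability.

\section{Organization of the paper and Main results}

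Our main result is the following.

\begin{quote}
{\bf Theorem A:} {\it Let $n\ge2$. A connected, properly embedded hypersurface $\Sigma\subset\R^{n+1}$ with constant mean curvature and finite index is either minimal or a round sphere.}
\end{quote}

It follows from local estimates that hold in manifolds with density. To state them we need two definitions.

\begin{definition}
A complete manifold with density has {\bf bounded geometry at scale $r_0$} if its injectivity radius is at least $r_0$ and
$$|\camb^j{\rm Rm}|\le r_0^{-2-j}\quad(0\le j\le5),\qquad |\camb^j\phi|\le r_0^{-j}\quad(1\le j\le3).$$
\end{definition}

This property passes to smaller scales, and $\R^{n+1}$ with $\phi\equiv0$ has it at every scale. From now on $n\ge2$, and $(\amb^{n+1},g,\phi)$ is connected and has bounded geometry at scale $r_0$.

\begin{definition}
Let $U\subset\amb$ be open and $\lambda>0$. A {\bf $\lambda$-boundary} in $U$ is a smooth hypersurface $\Sigma$, properly embedded in $U$, with the following properties. It is the relative boundary of an open set $E\subset U$ which lies locally on one side of it, and $H_\phi\equiv\lambda$ for the unit normal $N$ pointing into $E$.
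\end{definition}

A $\lambda$-boundary may be disconnected. A connected, properly embedded hypersurface of a simply connected $U$ separates $U$. Hence, if its weighted mean curvature is a nonzero constant, it is a $\lambda$-boundary with $\lambda=|H_\phi|$.

In Section \ref{Sect:Inscribed} we study the inscribed curvature $\mu$ of a $\lambda$-boundary. In Euclidean space, $1/\mu(x)$ is the radius of the largest ball in $E$ touching $\Sigma$ at $x$. Two facts are proved: the integral of $1/\mu$ is bounded by the volume of $E$, and $L_\phi\mu\ge\lambda\mu^2$ up to a lower order term.

The two-point computation behind the second fact is due to B. Andrews \cite{An} and to B. Andrews, M. Langford and J. McCoy \cite{ALM}. It was applied to minimal and constant mean curvature tori by S. Brendle \cite{Br1} and by B. Andrews and H. Li \cite{AL}, and to flows in Riemannian manifolds in \cite{Br2}. We prove in full the weighted version that we need.

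In Section \ref{Sect:Stable} we insert $\mu$ in the stability inequality, in the place where R. Schoen, L. Simon and S. T. Yau \cite{SSY} insert $|A|$. The new point is that the term $\lambda\mu^2$ gains one power of $\mu$. By interpolation, the estimate can then be closed with the volume of $E$, and no information on the area of $\Sigma$ is needed. We obtain:

\begin{quote}
{\bf Theorem B:} {\it Let $0<r\le r_0$ and let $\Sigma$ be a $\lambda$-boundary in $B_{2r}(p)$ of index $I<\infty$. Then
$$\lambda\,\Area(\Sigma\cap B_r(p))\le C(n)\,(1+I)^{\frac{2}{n+1}}\,r^{n-1}.$$}
\end{quote}

Both the dependence on $\lambda$ and the exponent of the index are sharp (see Remark \ref{Rem:Sharp}). When the second fundamental form is bounded, area bounds follow from the one-sided regular neighborhoods of W. Meeks and G. Tinaglia \cite{MT}. For surfaces of bounded index in three-manifolds, see \cite{BST}. In high dimensions, area bounds are a hypothesis of the regularity and compactness theory (cf. \cite{BCW}).

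Next, we prove a counterpart in all dimensions of the diameter estimates of \cite{Ro,ENR,Es}.

\begin{quote}
{\bf Theorem C:} {\it There is a constant $C_*=C_*(n)$ with the following property. Assume that $R:=C_*/\lambda\le r_0$, and let $\Sigma$ be a $\lambda$-boundary in $B_{2R}(p)$ with $p\in\Sigma$. Then the intrinsic ball of $\Sigma$ with center $p$ and radius $R$ is unstable.

Consequently, if $\lambda\ge C_*/r_0$, a connected $\lambda$-boundary in $\amb$ of index $I<\infty$ is compact, and its intrinsic diameter is at most $2C_*I/\lambda$.}
\end{quote}

The last result of Section \ref{Sect:Stable} holds for every $\lambda>0$. It moves the hypotheses of \cite{Es} and \cite{AdC,dCZ,INS} from the hypersurface to the ambient space. Set
$$\mathfrak h=\limsup_{R\to\infty}\frac1R\log V_\phi(B_R(p)).$$

\begin{quote}
{\bf Theorem D:} {\it Let $\Sigma$ be a connected $\lambda$-boundary in $\amb$ of finite index.
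\begin{enumerate}
\item There is a constant $C'$ such that $A_\phi(\Sigma\cap B_R(p))\le C'\,V_\phi(B_{R+r_0}(p))$ for all $p$ and $R$.
\item If $\amb$ is $\phi$-parabolic, then so is $\Sigma$.
\item If $\Sigma$ is stable, then $\inf_\Sigma q\le\mathfrak h^2/4$. If $A_\phi(\Sigma)=\infty$, then $\liminf_{x\to\infty}q(x)\le\mathfrak h^2/4$.
\end{enumerate}}
\end{quote}

In Section \ref{Sect:Applications} we deduce Theorem A and give further applications.

\begin{remark}
Embeddedness and properness are both used in the proofs. For $n\ge7$ we do not settle do Carmo's question for hypersurfaces which have self-intersections or are not proper. The method says nothing when $H_\phi=0$.
\end{remark}

We write $B_r$ for ambient balls and $D_r$ for intrinsic balls of $\Sigma$. The positive constants $c$, $C$ and those implied by $O(\cdot)$ depend only on $n$. Our curvature convention is $\sec(X,Y)=\ip{R(X,Y)Y}{X}$ for orthonormal $X,Y$.

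\section{The inscribed curvature and gradient Schr\"odinger operators}\label{Sect:Inscribed}

Let $\Sigma$ be a $\lambda$-boundary in $U$, with principal curvatures $\kappa_i$, and let $0<r\le r_0$. Consider the open subset $\Sigma^r=\{x\in\Sigma:\overline{B_r(x)}\subset U\}$. For $x\in\Sigma$ and $0<d(x,y)<r$, set
$$W(x,y)=\exp_x^{-1}y,\qquad k(x,y)=\frac{2\ip{W(x,y)}{N(x)}}{|W(x,y)|^2}.$$
We fix a large constant $\Lambda=\Lambda(n)\ge10$.

\begin{definition}
The {\bf inscribed curvature} at scale $r$ is the function on $\Sigma^r$ given by
$$\mu(x)=\max\Big\{\frac\Lambda r,\ \sup\big\{k(x,y):y\in\Sigma,\ 0<d(x,y)<r\big\}\Big\}.$$
\end{definition}

All the statements of this section are invariant under scaling, so we take $r=1$ in their proofs. Since $k\le2/d$, only the points $y$ with $d(x,y)\le2/\Lambda$ matter.

\begin{lemma}\label{Lem:Basic}
The function $\mu$ is finite and locally semiconvex, hence locally Lipschitz. It satisfies $\kappa_i\le\mu$ and $\lambda+|A|\le C\mu$. At each $x\in\Sigma^r$ one of the following holds:
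$$\text{\rm (a) }\mu(x)=\Lambda/r;\qquad\text{\rm (b) }\mu(x)=\max_i\kappa_i(x);\qquad\text{\rm (c) }\mu(x)=k(x,y)\text{ for some }y\in\Sigma\setminus\{x\}.$$
\end{lemma}

\begin{proof}
For $x$ near a given $x_0$, we may let $y$ range over the compact set $K=\Sigma\cap\overline{B_{1/2}(x_0)}$.

Take $\varepsilon>0$ small, and first consider $y=\exp^\Sigma_x(t\theta)$ with $|\theta|=1$ and $0<t\le2\varepsilon$. The numerator and denominator of $k$ are smooth in $(x,\theta,t)$, and they equal $t^2A(\theta,\theta)$ and $t^2$ up to higher order in $t$. So $k$ extends smoothly to $t=0$, with value $A(\theta,\theta)$.

The remaining points $y$ lie in $K\setminus D_\varepsilon(x_0)$. This set is at positive distance from $x_0$, because $\Sigma$ is properly embedded. Therefore, near $x_0$, $\mu$ is the maximum of a compact family of smooth functions with uniform $C^2$ bounds. This gives the semiconvexity, the three alternatives and $\kappa_i\le\mu$.

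Finally, $\lambda-1\le H\le n\mu$. Hence $\lambda\le n\mu+1$ and $\kappa_i\ge-1-(n-1)\mu$.
\end{proof}

For $\Omega\subset\amb$, let $\mathcal U_r(\Omega)$ denote its $r$-neighborhood.

\begin{lemma}\label{Lem:Volume}
For every measurable $\Omega\subset\Sigma^r$,
$$\int_\Omega\mu^{-1}\,dA_\phi\le C\,V_\phi\big(E\cap\mathcal U_r(\Omega)\big).$$
\end{lemma}

\begin{proof}
Let $x\in\Omega$, $0<t<1/(4\mu(x))$ and $z=\exp_x(tN)$. We claim that $x$ is the only point of $\Sigma$ at distance at most $t$ from $z$.

The function $d(\exp_xa,\exp_xb)^2-|a-b|^2$ vanishes to second order along $a=0$ and along $b=0$, so it is $O(|a|^2|b|^2)$. Let $y=\exp_xv\in\Sigma$ with $0<|v|\le2t$. Then $2\ip vN\le\mu|v|^2$, and for $\Lambda$ large
$$d(y,z)^2\ge|v-tN|^2-Ct^2|v|^2\ge t^2+(1-t\mu-Ct^2)|v|^2>t^2.$$
This proves the claim. It follows that the map $(x,t)\mapsto z$ is injective and takes values in $E\cap\mathcal U_1(\Omega)$.

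By the Riccati equation, the largest principal curvature $\sigma(t)$ of the parallel hypersurfaces satisfies $\sigma'\le\sigma^2+1$, with $\sigma(0)\le\mu$. So $\sigma\le2\mu$ in our range of $t$, and the Jacobian of the map is at least $e^{-2n\mu t}\ge e^{-n/2}$. Since $|\phi(z)-\phi(x)|\le1$, the area formula finishes the proof.
\end{proof}

We also need the first two derivatives of $W$. Take $r=1$ and let $x,y$ be at distance $0<d\le2/\Lambda$. Put $v=W(x,y)=d\,\ell$, with $|\ell|=1$, and identify $T_y\amb$ with $T_x\amb$ by parallel transport along the short geodesic. We write $a^\perp$ for the component of a vector $a$ orthogonal to $\ell$. Primes denote covariant derivatives at $s=0$.

\begin{lemma}\label{Lem:Expansion}
Let $\alpha(s)$ and $\beta(s)$ be curves through $x$ and $y$, with velocities $a$ and $b$ of length at most one. Set $W(s)=W(\alpha(s),\beta(s))$. Then $W'=DW(a,b)$, where the linear map $DW$ satisfies
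\begin{equation}\label{Eq:W1}
DW(a,b)=b-a+O\big(d^2(|a^\perp|+|b^\perp|)\big).
\end{equation}
If moreover $b=a-2\ip a\ell\ell+O(d^2)$, then
\begin{equation}\label{Eq:W2}
W''=DW(\alpha'',\beta'')-R(v,a)a-4d\ip a\ell R(a,\ell)\ell+O(d^2).
\end{equation}
\end{lemma}

\begin{proof}
By the chain rule, we may assume that $\alpha$ and $\beta$ are geodesics. In normal coordinates $\xi$ at $x$, the Christoffel symbols satisfy $\Gamma_\xi(u,u)=\frac23R(\xi,u)u+O(|\xi|^2|u|^2)$. Thus, modulo terms of fourth order, the vector $\exp_\xi^{-1}(\xi+u)$ has coordinates $u+\frac13R(\xi,u)u$. Its components in the radially parallel frame are
$$u+\tfrac13R(\xi,u)u-\tfrac16R(u,\xi)\xi.$$
We substitute $\xi=sa$ and
$$u=v+s\big(b-a+O(d^2)\big)-s^2\big(\tfrac13R(v,b)b+O(d^2)\big)+O(s^3).$$
The fourth order terms contribute $O(d^2)$ to the first two derivatives in $s$. We get $W'=b-a+O(d^2)$ and
$$W''=-\tfrac13R(v,a)a-\tfrac23R(v,b)b+\tfrac23R(a,b)v+\tfrac23R(a,v)(b-a)+O(d^2).$$
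When $a$ and $b$ are multiples of $\ell$, we have $W'=b-a$ exactly. So \eqref{Eq:W1} follows by linearity. Inserting $b=a-2\ip a\ell\ell+O(d^2)$ in the last display gives \eqref{Eq:W2}.
\end{proof}

We can now prove the differential inequality.

\begin{proposition}\label{Prop:Subsolution}
In the sense of distributions on $\Sigma^r$,
$$L_\phi\,\mu\ge\lambda\mu^2-Cr^{-2}\mu.$$
\end{proposition}

\begin{proof}
A semiconvex function has a second order expansion almost everywhere, and the singular part of its distributional Laplacian is nonnegative. Also, $\ricd$ is bounded. So it suffices to prove that
\begin{equation}\label{Eq:Viscosity}
\Delta_\phi f+|A|^2f\ge\lambda f^2-Cf\quad\text{at }x
\end{equation}
whenever $f$ is smooth, $f\ge\mu$ near $x$, and $f(x)=\mu(x)$. We write $X=\camb\phi$, so that
\begin{equation}\label{Eq:H}
H=\lambda+\ip XN,\qquad \ip{\nabla H}{a}=\ip{\camb_aX}{N}-A(a,\nabla\phi)\quad\text{for }a\in T\Sigma.
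\end{equation}
We follow the alternatives of Lemma \ref{Lem:Basic}.

\medskip
{\bf Case (a).} Here $f$ has a local minimum at $x$, so $\Delta_\phi f\ge0$. Since $f(x)=\Lambda$ and $\lambda\le C\Lambda$, we obtain \eqref{Eq:Viscosity}.

\medskip
{\bf Case (b).} Simons' identity reads $\Delta A=\nabla^2H+HA^2-|A|^2A+O(1+|A|)$. Differentiating \eqref{Eq:H} and using the Codazzi equation, we get
$$\nabla^2H=-\nabla_{\nabla\phi}A-\ip XNA^2+O(1+|A|).$$
Therefore
$$\Delta A+\nabla_{\nabla\phi}A+|A|^2A=\lambda A^2+O(1+|A|).$$
Take a unit eigenvector $e$ for the largest principal curvature at $x$, and extend it by parallel transport along the geodesics of $\Sigma$ issuing from $x$. Then $f-A(e,e)$ has a local minimum, equal to zero, at $x$. This gives \eqref{Eq:Viscosity}.

\medskip
{\bf Case (c).} The function
$$Z=\tfrac12f\,|W|^2-\ip WN,$$
where $f$ and $N$ are evaluated at the first point, is nonnegative on $\Sigma\times\Sigma$ near $(x,y)$ and vanishes at $(x,y)$.

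We use the notation of Lemma \ref{Lem:Expansion}. Unless otherwise indicated, quantities are evaluated at $x$, and $\top$ denotes projection onto $T_x\Sigma$. Let $e_i$ be principal directions and $\ell_i=\ip\ell{e_i}$. The equation $Z=0$ says that
\begin{equation}\label{Eq:Contact}
\ip\ell N=\tfrac12fd.
\end{equation}
Hence the reflection $T$ in the hyperplane $\ell^\perp$ sends $N$ to the unit vector $\hat N:=N-fv$. We also set
$$Q=\sum_i(f-\kappa_i)\ell_i^2\ge0.$$

{\it The normal at $y$.} The set $\{Z(x,\cdot)<0\}$ is the image under $\exp_x$ of the open ball with center $N/f$ and radius $1/f$. It is connected and disjoint from $\Sigma$, and it contains $\exp_x(tN)$ for small $t>0$. So it is contained in $E$. Since $y$ lies on its boundary, $N(y)$ is its inner unit normal at $y$. By \eqref{Eq:W1}, the gradient of $Z(x,\cdot)$ at $y$ is $-\hat N+O(d^2)$. Thus
\begin{equation}\label{Eq:Normal}
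N(y)=\hat N+O(d^2).
\end{equation}
This is where we use that $\Sigma$ is a boundary. In particular, $T_y\Sigma$ has an orthonormal basis $\bar e_i=Te_i+O(d^2)$.

\medskip
{\it First derivatives.} Differentiate $Z$ in a direction $a\in T_x\Sigma$, keeping $y$ fixed. By \eqref{Eq:W1},
\begin{equation}\label{Eq:First}
\tfrac12d^2\ip{\nabla f}{a}=f\ip va-A(v^\top,a)+O(d^2|a^\perp|).
\end{equation}
In particular $d|\nabla f|\le Cf$. For $a=\ell^\top$ we have $|a^\perp|\le\frac12fd$ by \eqref{Eq:Contact}, and so
\begin{equation}\label{Eq:First2}
d\ip{\nabla f}{\ell}=2Q+O(fd^2).
\end{equation}

{\it Second derivatives.} For each $i$, move $x$ and $y$ along the geodesics of $\Sigma$ with velocities $e_i$ and $\bar e_i$. Then
$$0\le Z_i''=\tfrac12d^2f_i''+2f_i'\ip v{W_i'}+f|W_i'|^2-2\ip{W_i'}{N_i'}-\ip{\hat N}{W_i''}-\ip v{N_i''}.$$
We sum over $i$. The first term gives $\frac12d^2\Delta f$.

We have $W_i'=-2\ell_i\ell+O(d^2)$ and $N_i'=-\kappa_ie_i$. Using $|A|+d|\nabla f|\le Cf$ and \eqref{Eq:First2}, the next three terms give
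\begin{equation}\label{Eq:S1}
-4d\ip{\nabla f}{\ell}+4Q+O(fd^2)=-4Q+O(fd^2).
\end{equation}

The accelerations of our curves add up to $HN$ at $x$ and to $H(y)N(y)$ at $y$, and $|H|\le\lambda+1\le Cf$ at both points. Moreover, by \eqref{Eq:Contact},
$$\sum_i\ell_iR(e_i,\ell)\ell=R(\ell^\top,\ell)\ell=O(fd).$$
So \eqref{Eq:W1}, \eqref{Eq:W2} and \eqref{Eq:Normal} yield
$$\sum_iW_i''=H(y)\hat N-HN-\sum_iR(v,e_i)e_i+O(fd^2).$$
Since $\ip{\hat N}{N}=1-\frac12f^2d^2$ and $|\hat N-N|=fd$, the fifth term gives
\begin{equation}\label{Eq:S2}
H-H(y)-\tfrac12d^2Hf^2+\Ric(v,N)+O(fd^2).
\end{equation}

The Codazzi equation implies $({\rm div}A)(a)=\ip{\nabla H}{a}-\Ric(a,N)$. Hence the last term gives
\begin{equation}\label{Eq:S3}
({\rm div}A)(v^\top)+|A|^2\ip vN=\ip{\nabla H}{v}-\Ric(v^\top,N)+\tfrac12d^2|A|^2f.
\end{equation}
As $|v-v^\top|=\frac12fd^2$, the two Ricci terms cancel up to $O(fd^2)$. Adding up and discarding $-4Q\le0$, we obtain
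\begin{equation}\label{Eq:Second}
0\le\tfrac12d^2\big(\Delta f+|A|^2f-Hf^2\big)+H-H(y)+\ip{\nabla H}{v}+Cfd^2.
\end{equation}

{\it The density.} We have $X(y)=X+\camb_vX+O(d^2)$. By \eqref{Eq:H} and \eqref{Eq:Normal},
$$H(y)-H=\ip{\camb_vX}{N}-f\ip Xv+O(fd^2).$$
We now use \eqref{Eq:H} again, then \eqref{Eq:Contact} and \eqref{Eq:First} with $a=\nabla\phi$:
\begin{align*}
H-H(y)+\ip{\nabla H}{v}&=f\ip Xv-A(v^\top,\nabla\phi)+O(fd^2)\\
&=\tfrac12d^2\big(\ip{\nabla\phi}{\nabla f}+f^2\ip XN\big)+O(fd^2).
\end{align*}
Insert this in \eqref{Eq:Second} and divide by $d^2/2$. Since $H-\ip XN=\lambda$, we get \eqref{Eq:Viscosity}.
\end{proof}

\section{Weighted stable hypersurfaces}\label{Sect:Stable}

\subsection{The area estimate}

The following lemma bounds the area of a stable region by the nearby enclosed volume.

\begin{quote}
{\bf Main Lemma:} {\it Let $\Sigma$ be a $\lambda$-boundary in $U$, and let $0<r\le r_0$. Let $\zeta:\Sigma\to[0,1]$ be a Lipschitz function with $|\nabla\zeta|\le4/r$, whose support is compact and contained in a stable open subset of $\Sigma^r$. Then
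$$\lambda\,A_\phi(\{\zeta=1\})\le\frac{C}{r^2}\,V_\phi\big(E\cap\mathcal U_r(\supp\zeta)\big).$$}
\end{quote}

\begin{proof}
Take $r=1$ and $\eta=\zeta^4$. All the integrals below are taken with respect to $dA_\phi$, and they are finite by Lemma \ref{Lem:Basic}.

Testing Proposition \ref{Prop:Subsolution} against $\mu\eta^2$, we get
$$\lambda\int\mu^3\eta^2\le\int\Big(q\mu^2\eta^2-\ip{\nabla\mu}{\nabla(\mu\eta^2)}\Big)+C\int\mu^2\eta^2.$$
On the other hand, \eqref{Eq:Stable} with $u=\mu\eta$ says that
$$\int\Big(q\mu^2\eta^2-\ip{\nabla\mu}{\nabla(\mu\eta^2)}\Big)\le\int\mu^2|\nabla\eta|^2.$$
Set $J=\int\mu^3\zeta^8$ and $M=\int_{\supp\zeta}\mu^{-1}$. The two inequalities above and H\"older's inequality give
$$\lambda J\le C\int\mu^2\zeta^6\le C\,J^{3/4}M^{1/4}.$$
That is, $J\le C\lambda^{-4}M$. Using H\"older's inequality once more,
$$A_\phi(\{\zeta=1\})\le\int\zeta^2\le J^{1/4}M^{3/4}\le C\lambda^{-1}M.$$
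We conclude by Lemma \ref{Lem:Volume}.
\end{proof}

To pass from stability to finite index, we cover $\Sigma$ by balls whose radius is the local scale of stability. Coverings of this type were used by A. Song \cite{So}.

\begin{proof}[Proof of Theorem B]
Normalize $r=1$ and $\phi(p)=0$. Then weighted and unweighted measures are comparable in $B_2(p)$.

For $x\in B_1(p)$, let $j(x)$ be the least integer $j\ge2$ such that $\Sigma\cap B_{2^{-j}}(x)$ is stable. It exists because $\Sigma$ is smooth and properly embedded.

Fix $j$ and put $s=2^{-j}$. If $j(x)=j$, apply the Main Lemma at scale $s$, with $\zeta=1$ on $B_{s/4}(x)$ and $\zeta=0$ outside $B_{s/2}(x)$. We get
\begin{equation}\label{Eq:Local}
\lambda\,\Area(\Sigma\cap B_{s/4}(x))\le Cs^{n-1}.
\end{equation}

Choose a maximal $s/4$-separated subset of $\{x:j(x)=j\}$, and let $m_j$ be its cardinality. Volume comparison gives $m_j\le C2^{j(n+1)}$.

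If $j\ge3$, then $\Sigma\cap B_{2s}(x)$ is unstable for each chosen point $x$. Each of these balls meets at most $C$ of the others, so at least $cm_j$ of them are pairwise disjoint. Functions with disjoint supports are orthogonal for the form \eqref{Eq:Stable}, hence $m_j\le CI$.

The balls $B_{s/4}(x)$, over all $j$ and all chosen points, cover $B_1(p)$. By \eqref{Eq:Local},
$$\lambda\,\Area(\Sigma\cap B_1(p))\le C\sum_{j\ge2}\min\big\{1+I,\,2^{j(n+1)}\big\}\,2^{-j(n-1)}\le C(1+I)^{\frac2{n+1}}.$$
In the last step we split the sum where $2^{j(n+1)}=1+I$. Both parts are geometric series, since $n\ge2$.
\end{proof}

\begin{remark}\label{Rem:Sharp}
Theorem B is sharp in $\R^{n+1}$.

If $\lambda r$ is large, let $E$ be a lattice of disjoint balls of radius $n/\lambda$, with spacing $3n/\lambda$. Then $I$ is comparable to $(\lambda r)^{n+1}$, and both sides of the estimate are comparable to $\lambda^2r^{n+1}$.

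If $\lambda r$ is small, one can stack about $(\lambda r)^{-1}$ disjoint layers in $B_{2r}$, each bounded by two spherical caps of radius $n/\lambda$. The caps are graphs, so $I=0$, and both sides are comparable to $r^{n-1}$.
\end{remark}

\subsection{The radius estimate}

We recall the usual lower bound for the area. Suppose that $r_0\ge1$, that $|H|\le2$, and that $D_1(p)$ is relatively compact in $\Sigma$. Let $\rho$ be the ambient distance to $p$. On $D_t(p)$, $t\le1$, we have $\rho\le t$ and $\Delta(\rho^2/2)\ge n-Ct$. By the divergence theorem and the coarea formula, $e^{Ct}t^{-n}\Area(D_t(p))$ is nondecreasing. Hence
\begin{equation}\label{Eq:Lower}
\Area(D_1(p))\ge c.
\end{equation}

\begin{proof}[Proof of Theorem C]
Normalize $\lambda=1$ and $\phi(p)=0$, so that $R=C_*$. Then $|\camb\phi|\le1/R$ and $|\ricd|\le C/R^2$, and $|\phi|\le2$ in $B_{2R}(p)$. If $R$ is large, it follows that $\frac12\le H\le2$ and
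$$q\ge\frac{H^2}{n}-\frac{C}{R^2}\ge\frac1{8n}.$$
Since $\Sigma$ is properly embedded in $B_{2R}(p)$, the ball $D_R(p)$ is relatively compact. Suppose that it is stable, and set $a(t)=A_\phi(D_t(p))$.

Let $\delta=4\sqrt n$. For $t+\delta<R$, apply \eqref{Eq:Stable} to the function which equals $1$ on $D_t(p)$ and decreases linearly to $0$ on $\partial D_{t+\delta}(p)$. We get $a(t+\delta)\ge2a(t)$. Together with \eqref{Eq:Lower}, this gives
$$a(R/2)\ge c\,2^{R/(2\delta)}.$$
Now apply the Main Lemma with $r=R$, taking $\zeta=1$ on $D_{R/2}(p)$ and $\zeta=0$ outside $D_{3R/4}(p)$. We get
$$a(R/2)\le CR^{n-1}.$$
These two bounds are incompatible if $C_*(n)$ is large enough.

For the last assertion, note that $\Sigma$ is complete. If it contained a minimizing geodesic of length $2RI$, it would contain $I+1$ disjoint intrinsic balls of radius $R$. All of them would be unstable, which is impossible. So the diameter is at most $2RI$, and $\Sigma$ is compact.
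\end{proof}

\subsection{Growth and parabolicity}

Recall that a complete manifold with density is $\phi$-parabolic if, and only if, every compact set has zero $\phi$-capacity (cf. \cite{Gr,Es}). This means that there are compactly supported Lipschitz functions, equal to $1$ on the set, with arbitrarily small weighted Dirichlet energy.

\begin{proof}[Proof of Theorem D]
Normalize $r_0=10$, and let $\{p_a\}$ be a maximal $1$-separated subset of $\amb$. Here $C'$ denotes constants depending on $n$, $\lambda$ and the index. By Theorem B,
\begin{equation}\label{Eq:Net}
A_\phi(\Sigma\cap B_1(p_a))\le C'e^{\phi(p_a)}.
\end{equation}
Let us prove each item.

\begin{enumerate}
\item The balls $B_1(p_a)$ cover $\amb$. The balls $B_{1/2}(p_a)$ are disjoint and have weighted volume at least $c\,e^{\phi(p_a)}$. So it suffices to sum \eqref{Eq:Net} over the balls $B_1(p_a)$ which meet $B_R(p)$.

\item We discretize as in \cite{Ka}. Take a smooth partition of unity $\{\chi_a\}$ subordinate to $\{B_2(p_a)\}$, with $|\camb\chi_a|\le C$. Given a compactly supported Lipschitz function $\eta$ on $\amb$, let $\eta_a$ be its mean over $B_1(p_a)$, and set $\tilde\eta=\sum_a\eta_a\chi_a$. The local Poincar\'e inequality gives
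$$\sup_{B_1(p_b)}|\camb\tilde\eta|^2\le C\max_{d(p_a,p_b)\le3}|\eta_a-\eta_b|^2\le C\int_{B_4(p_b)}|\camb\eta|^2\,dv.$$
Multiplying by \eqref{Eq:Net} and summing over $b$, we get
$$\int_\Sigma|\nabla\tilde\eta|^2\,dA_\phi\le C'\int_\amb|\camb\eta|^2\,dV_\phi.$$
The restriction of $\tilde\eta$ to $\Sigma$ has compact support. If $\eta=1$ on $\mathcal U_3(K)$, then $\tilde\eta=1$ on $K$. Hence every compact $K\subset\Sigma$ has zero $\phi$-capacity in $\Sigma$.

\item We use the test functions of R. Brooks \cite{Bro}. Let $\rho$ be the ambient distance to $p$, and suppose that $\liminf_{x\to\infty}q>\beta^2$ for some $\beta>\mathfrak h/2$. Since the index is finite, there is $R_0$ such that $\Sigma\cap\{\rho>R_0\}$ is stable and $q\ge\beta^2$ there.

Fix $\alpha\in(\mathfrak h/2,\beta)$, and a cut-off function $\chi$ which vanishes for $\rho\le R_0+1$ and equals $1$ for $\rho\ge R_0+2$. For $R>R_0+2$ set
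$$u=\chi\min\{1,e^{-\alpha(\rho-R)}\}.$$
By item 1, both $u$ and $|\nabla u|$ belong to $L^2(dA_\phi)$. So \eqref{Eq:Stable} applies to $u$ by approximation, and it gives
$$(\beta^2-\alpha^2)\int_\Sigma u^2\,dA_\phi\le\int_\Sigma|\nabla\chi|^2\,dA_\phi.$$
Letting $R\to\infty$, we get $A_\phi(\Sigma)<\infty$. This proves the second assertion.

If $\Sigma$ is stable and $q\ge\beta^2$ everywhere, we may take $\chi\equiv1$. The same inequality is then absurd, which proves the first assertion. \qedhere
\end{enumerate}
\end{proof}

Combining item 2 with Espinar's theorem \cite{Es}, quoted in the Introduction, we obtain a version of that theorem with no parabolicity hypothesis on $\Sigma$.

\begin{corollary}
Assume that $\amb$ is $\phi$-parabolic and $\ricd\ge0$. Then every connected stable $\lambda$-boundary in $\amb$ is totally geodesic, and $\ricd(N,N)\equiv0$ along it.
\end{corollary}

\section{Applications}\label{Sect:Applications}

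\subsection{Euclidean space}

\begin{proof}[Proof of Theorem A]
Assume that $H\ne0$. Since $\R^{n+1}$ is simply connected, $\Sigma$ is a $\lambda$-boundary with $\lambda=|H|$. Euclidean space has bounded geometry at every scale, so $\Sigma$ is compact by Theorem C. By Alexandrov's theorem \cite{Al}, a compact, connected, embedded hypersurface of constant mean curvature is a round sphere.
\end{proof}

A hypersurface is {\bf weakly stable} if \eqref{Eq:Stable} holds for the functions of mean zero. This is the notion that arises in the isoperimetric problem, and it implies that the index is at most one. Hence:

\begin{corollary}
Round spheres are the only connected, properly embedded, weakly stable hypersurfaces of $\R^{n+1}$ with nonzero constant mean curvature.
\end{corollary}

There is also a statement for hypersurfaces with boundary.

\begin{corollary}
Let $\Sigma\subset\R^{n+1}$ be a compact, embedded, stable hypersurface with boundary and constant mean curvature $H\neq0$. Then
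$${\rm dist}_{\R^{n+1}}(p,\partial\Sigma)\le\frac{2C_*(n)}{|H|}\quad\text{for all }p\in\Sigma.$$
\end{corollary}

\begin{proof}
Otherwise, the component of $\Sigma\cap B_{2C_*/|H|}(p)$ through $p$ is properly embedded in that ball. It is then a stable $|H|$-boundary there, which contradicts Theorem C.
\end{proof}

\subsection{Other ambient spaces}

Let $\phi\equiv0$. By \eqref{Eq:Lower}, after scaling, a connected noncompact $\lambda$-boundary in $\amb$ has infinite area. So item 3 of Theorem D applies to it if its index is finite. Since $|A|^2\ge\lambda^2/n$, we get
\begin{equation}\label{Eq:Entropy}
\frac{\lambda^2}{n}+\inf\Ric\le\frac{\mathfrak h^2}{4}.
\end{equation}
If $\Ric\ge0$, then $\mathfrak h=0$ by Bishop's inequality. In hyperbolic space, $\Ric=-n\,g$ and $\mathfrak h=n$. Thus:

\begin{corollary}
Let $\Sigma$ be a connected, noncompact, properly embedded hypersurface with constant mean curvature and finite index.
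\begin{enumerate}
\item If $\Sigma$ bounds a domain in a manifold of bounded geometry with $\Ric\ge0$, then $\Sigma$ is minimal.
\item If $\Sigma\subset\mathbb H^{n+1}$, then $|H|\le\frac n2\sqrt{n+4}$.
\end{enumerate}
\end{corollary}

The order $n^{3/2}$ in item 2 cannot be improved. Consider the tube of radius $t$ about a totally geodesic $\mathbb H^k\subset\mathbb H^{n+1}$, and put $m=n-k$. The bottom of its spectrum is $(k-1)^2/(4\cosh^2t)$, and $q=m/\sinh^2t-k/\cosh^2t$. So it is stable when $m\coth^2t\le(k+1)^2/4$. For $n$ large and $k=\lfloor n/2\rfloor$ we can choose $t$ with equality. Then $H\ge m\coth t=\frac12(k+1)\sqrt m$.

A closed manifold with density has bounded geometry at some scale. Covering it by finitely many balls, Theorem B gives:

\begin{corollary}
Let $(\amb^{n+1},g,\phi)$ be closed. There is a constant $C_\amb$ such that, for all $\lambda>0$, every $\lambda$-boundary $\Sigma$ in $\amb$ satisfies
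$$\lambda\,A_\phi(\Sigma)\le C_\amb\,\big(1+{\rm Index}(\Sigma)\big)^{\frac2{n+1}}.$$
\end{corollary}

\subsection{Mean Curvature Flow with forcing}

Let $\phi(x)=\ip xe$ on $\R^{n+1}$, where $|e|=1$. A hypersurface with $H_\phi\equiv\lambda$ moves by translation with velocity $e$ under the flow with normal velocity $(H-\lambda)N$. It is called a {\bf $\lambda$-translating soliton}. Here $r_0=1$, $\ricd\equiv0$ and $\mathfrak h=1$. Since $|H|\ge|\lambda|-1$, item 3 of Theorem D yields:

\begin{corollary}
A connected, properly embedded, stable $\lambda$-translating soliton in $\R^{n+1}$ satisfies $|\lambda|\le1+\frac12\sqrt n$.
\end{corollary}

This is asymptotically sharp as $n\to\infty$. Indeed, on a round cylinder $\mathbb S^{n-1}\times\R e$ we have $q=\lambda^2/(n-1)$, and the bottom of the spectrum of $-\Delta_\phi$ is $1/4$. So the cylinder is stable exactly when $|\lambda|\le\frac12\sqrt{n-1}$.

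\end{document}
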